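\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\sym}{\mathfrak S}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\wreath}{\mathbin{\mathrm{wr}}}

\begin{document}

\title[Polynomial systems with distinct roots]{The homotopy type of the space of polynomial systems with distinct roots}
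\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the space of systems of $n\geq2$ algebraic equations in $n$ unknowns whose roots are all simple. First, for sufficiently ample equations on any smooth projective variety, we prove that this space has the homotopy type of its $C^\infty$ analogue, in a range that tends to infinity with the ampleness. Second, we compute its fundamental group. This settles the Dolgachev--Libgober problem for sufficiently ample zero-dimensional complete intersections. For Laurent polynomials with large Newton polytopes sharing a smooth normal fan, the group is an explicit virtually abelian group. Up to at most one quadratic extension, every algebraic function of the coefficients that branches only along the bifurcation set is then expressed by radicals of the roots, the Jacobians and the facet resultants.
\end{abstract}

\maketitle
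\tableofcontents

\section{Introduction}

\subsection{Problem 1}
Let $X$ be a smooth connected complex projective variety of dimension $n\geq2$, let $D\subset X$ be a reduced divisor, possibly empty, and put $T:=X\setminus D$. Let $E$ be a vector bundle of rank $n$ on $X$. An element of $V:=H^0(X,E)$ is a system of $n$ equations in $n$ unknowns, and we call its zeros \emph{roots}. Over the Zariski-open set
\[
\cU:=\{f\in V:\text{ all roots of $f$ are simple and lie in $T$}\}
\]
the roots form a covering of degree $N:=c_n(E)$.

For monic polynomials in one variable, the corresponding space is the configuration space of the plane, which classifies the Artin braid group $\Br_N$. In several variables, the roots of a system are a very special configuration: the roots of $n$ forms of the same large degree on $\PP^n$ depend on about $nN/n!$ parameters, instead of $nN$. The first problem is to determine the homotopy type of $\cU$ in spite of this rigidity.

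The answer is given by the space
\[
\cS:=\left\{f\in C^\infty(X,E):\begin{array}{l}\text{every zero $x$ of $f$ lies in $T$, and}\\ \text{$df_x$ is a complex linear isomorphism}\end{array}\right\},
\]
with the $C^\infty$ topology. Recall that $E$ is \emph{$d$-jet ample} if $V\to\bigoplus_iE/\mathfrak m_{x_i}^{m_i}E$ is onto for all distinct points $x_i$ and all $m_i\geq1$ with $\sum m_i\leq d+1$. Any bundle becomes $d$-jet ample after twisting by a high power of an ample line bundle.

\begin{theorem}\label{thm:main}
Let $k\geq1$, and let $E$ be $d$-jet ample with $d\geq(18n(k+1))^{n+1}$. Then the inclusion $\cU\subset\cS$ induces a bijection on $\pi_i$ for $i\leq k$ and a surjection on $\pi_{k+1}$.
\end{theorem}

The space $\cS$ is accessible by standard homotopy theory. Let $\Fr\to T$ be the bundle of complex linear isomorphisms $T_xX\to E_x$, and let $\cC_N$ be the space of $N$-element subsets of $\Fr$ that project injectively to $T$. Recording the roots of $f$ and its differentials at the roots gives a fibration
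\begin{equation}\label{eq:fib}
\Phi\longrightarrow\cS\longrightarrow\cC_N .
\end{equation}
To describe the fibre, let $X_0$ be the complement in $X$ of small open balls around the roots. Then $\Phi$ is the space of sections of the unit sphere bundle of $E$ over $X_0$ whose boundary values are given by the differentials. Theorem \ref{thm:main} says that, through dimension $k$, the space $\cU$ is built from a configuration space and a space of sections of a sphere bundle, as in \eqref{eq:fib}.

\begin{remark}
\textbf{1.} The theorem passes to covering spaces. In particular, it describes the low-dimensional homotopy type of the Galois closure of the root covering, and the homology of $\cU$ with arbitrary local coefficients. The range does not depend on the coefficients.

\textbf{2.} The bound on $d$ is independent of $X$ and $D$. We have not tried to optimise it.
\end{remark}

\subsection{Problem 2}
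The second problem is to compute $\pi_1(\cU)$. Put $\Gamma:=\pi_1(\Fr)$, a central extension of $\pi_1(T)$ by a cyclic group. Since $n\geq2$, we have $\pi_1(\cC_N)=\Gamma\wreath\sym_N$. We denote by $X^{E-TX}$ the Thom spectrum of the virtual bundle $E-TX$.

\begin{theorem}\label{thm:pi1}
Let $E$ be $(36n)^{n+1}$-jet ample. Then there is an exact sequence
\[
\pi_2(\Fr)^N\longrightarrow\pi_2\big(X^{E-TX}\big)\longrightarrow\pi_1(\cU)\longrightarrow\Gamma\wreath\sym_N .
\]
The last map has central kernel, and its image contains the commutator subgroup.
\end{theorem}

For sparse systems, this sequence can be made explicit. Let $P_1,\ldots,P_n$ be $n$-dimensional lattice polytopes with the same smooth normal fan, and let $v_1,\ldots,v_m\in\Z^n$ be the primitive generators of its rays. Take for $V$ the vector space of systems $f=(f_1,\ldots,f_n)$ of Laurent polynomials with $f_i$ supported in $P_i$, and for $\cU$ the set of systems with $N=\mathrm{MV}(P_1,\ldots,P_n)$ simple roots in $(\C^\star)^n$. This is the setting of Problem 1 for a toric variety with its boundary $D=\bigcup D_\alpha$. The complement of $\cU$ is the \emph{bifurcation set}. It is the union of the discriminant and of the \emph{facet resultants} $\{R_\alpha=0\}$, which consist of the systems with a root on $D_\alpha$.

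Attach to each root $x$ the point
\[
\big(x,J_f(x)\big)\in(\C^\star)^{n+1},\qquad J_f:=\det\big(x_l\,\partial f_i/\partial x_l\big).
\]
A loop in $\cU$ moves these points by an element $g\in\Z^{n+1}\wreath\sym_N$. Let $(\mathrm{pos}(g),\mathrm{jac}(g))\in\Z^n\times\Z$ be the sum of the $N$ components of $g$, and let $\mathrm{sgn}(g)\in\Z/2$ be the parity of its permutation. The loop also defines the vector $\rho\in\Z^m$ of winding numbers of $R_1,\ldots,R_m$. Put $\kappa_\alpha:=1+\sum_i\min_{P_i}\langle\,\cdot\,,v_\alpha\rangle$ and
\[
\mathcal G:=\left\{(g,\rho)\in(\Z^{n+1}\wreath\sym_N)\times\Z^m:\begin{array}{l}\mathrm{pos}(g)=\sum\rho_\alpha v_\alpha,\\ \mathrm{jac}(g)\equiv\mathrm{sgn}(g)+\sum\rho_\alpha\kappa_\alpha \bmod 2\end{array}\right\}.
\]

\begin{theorem}\label{thm:toric}
Assume that all edges of the $P_i$ have lattice length at least $(36n)^{n+1}$. Then $(g,\rho)$ defines a surjection $\pi_1(\cU)\to\mathcal G$, whose kernel is

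-- of order $2$, if some $u\in\Z^n$ satisfies $\langle u,v_\alpha\rangle\equiv\kappa_\alpha \bmod 2$ for all $\alpha$,

-- trivial otherwise.
\end{theorem}

\begin{corollary}\label{cor:toric}
In the setting of Theorem \ref{thm:toric}, the following hold.

1. Consider the maximal algebraic extension of $\C(V)$ unramified over $\cU$. It has degree $2$ in the first case, and $1$ in the second, over the subfield generated by all radicals of the coordinates of the roots $x$, of the Jacobians $J_f(x)$ and of the resultants $R_\alpha$.

2. Let $2\leq i\leq 2n-3$, and let the edges have length at least $(18n(i+1))^{n+1}$. Then $\pi_i(\cU)$ has rank $N+b_{i+1}(X)$ for odd $i$, and rank $0$ for even $i$.
\end{corollary}

\begin{remark}\label{rem:Pn}
\textbf{1.} The first case of Theorem \ref{thm:toric} occurs exactly when $K_X\otimes\det E$ has a square root. In both cases $\pi_1(\cU)$ is virtually abelian and has torsion, so $\cU$ is not aspherical.

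\textbf{2.} Consider $n$ forms on $\PP^n$ of degrees $d_i\geq(36n)^{n+1}$, with $D=\varnothing$, and put $e:=\sum d_i-n-1$. If $e$ is odd, then $\pi_1(\cU)$ is a central extension of $(\Z/e)\wreath\sym_N$ by $\Z$. If $e$ is even, it is a central extension of a subgroup of index $2$ in $(\Z/e)\wreath\sym_N$ by $\Z\oplus\Z/2$.
\end{remark}

\subsection{Discussions}

\subsubsection{Fundamental groups and their monodromy quotients}
Galois groups and braid monodromy groups of sparse systems were studied by Esterov \cite{E} and by Esterov and Lang \cite{EL1,EL2}. In \cite[Section 1.3]{EL2}, these groups are presented as approximations to the fundamental group of the base of the root covering, in connection with the problem of Dolgachev and Libgober \cite{DL} on discriminant complements. That problem has been solved for sufficiently ample divisors on curves \cite{DL,Sh} and for hypersurfaces of $\PP^n$ \cite{Lo}. We know of no earlier computation for square systems of large degree in $n\geq2$ variables. The first equation defining $\mathcal G$ is the constraint on the product of the roots that plays a central part in \cite{EL1,EL2}.

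\subsubsection{Homotopy versus homology}
Theorem \ref{thm:main} belongs to the family of results that began with Segal's theorem on rational functions \cite{Se}. The closest earlier result is Aumonier's $h$-principle \cite{Au}, which identifies the integral homology of $\cU$, in a range, with that of a space of continuous sections of a jet bundle. We use it as an input. It does not compute homotopy groups: the section space in question has nilpotent fundamental group, whereas $\pi_1(\cU)$ surjects onto $\sym_N$. On curves, a cohomological comparison with smooth sections was made by Banerjee \cite{Ba}.

\subsubsection{The method and its sources}
We study the first non-zero homology group $M$ of the homotopy fibre of $\cU\to\cS$, as a module over $\pi_1(\cU)$. Homological arguments show that $M$ has no non-zero quotient that depends on boundedly many roots only. The main new step shows that $M$ must have such a quotient. It is obtained by making several disjoint clusters of roots collide at the same time. This is modelled on the notion of polynomial degree in twisted homological stability and in the theory of FI-modules \cite{CEF}, although no stabilisation maps between the spaces $\cU$ are used.

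The central element $\mu$ of Section \ref{sec:rel} is the counterpart of the one found by Moishezon and Teicher in their study of branch curves, see \cite{Tc,ADKY}. The space $\cS$ is a variant of the configuration-section spaces of \cite{PT}. Our treatment of its homology adapts the stability argument of \cite{RW} and the scanning method of \cite{McD,MS}.

\subsubsection{What remains open}
The proofs require jet ampleness along $D$ as well as on $T$. They do not cover small supports, singular normal fans, or polytopes with different normal fans.

\section{Proofs for Problem 1}

\subsection{Reductions}
Fix $k$ and $d$ as in Theorem \ref{thm:main}, and put $r:=2k+2$. Fix a base point $f_0\in\cU$ with set of roots $\cN$, and write $G:=\pi_1(\cU,f_0)$ and $\bar G:=\pi_1(\cS,f_0)$.

The complement of $\cU$ in $V$ is a hypersurface. By Lemma \ref{lem:gen} below, a general point of any of its components has either one double root in $T$ or one simple root on $D$. We call the corresponding meridians in $G$ \emph{half-twists} and \emph{boundary loops}. They generate $G$. A half-twist involves two elements of $\cN$, and a boundary loop involves one. A meridian \emph{avoids} a subset $S\subset\cN$ if it involves no element of $S$. Let
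\[
P_S\subset K_S\subset H_S
\]
be the subgroups generated respectively by the squares of the half-twists, by the half-twists, and by all the meridians that avoid $S$. We write $M_H$ for the coinvariants of a module $M$ under a group $H$.

The theorem follows from three propositions, proved in Sections \ref{sec:AB} and \ref{sec:C}.

\begin{proposition}\label{prop:A}
The space $\cS$ is connected, and $G\to\bar G$ is surjective with solvable kernel.
\end{proposition}

The homotopy fibre $F$ of $\cU\to\cS$ is therefore connected. Suppose that $H_j(F;\Z)\neq0$ for some $1\leq j\leq k$. Take the least such $j$ and put $M:=H_j(F;\Z)$. This is a module over $\bar G$, hence over $G$.

\begin{proposition}\label{prop:B}
We have $M_{H_S}=0$ whenever $|S|=5r$.
\end{proposition}

\begin{proposition}\label{prop:C}
We have $M_{H_S}\neq0$ for some $S$ with $|S|\leq5r$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
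The group $H_S$ decreases when $S$ increases, so the last two propositions contradict each other. Hence $H_j(F;\Z)=0$ for $1\leq j\leq k$. In particular $\pi_1(F)$ is perfect. It is also solvable, being an extension of $\ker(G\to\bar G)$ by an abelian group. Thus it is trivial, and $F$ is $k$-connected by the Hurewicz theorem.
\end{proof}

\subsection{Generic sections}
Call a finite subscheme $\xi\subset X$ \emph{admissible} if it is curvilinear of length at most $8r$, and each of its components either lies in $T$ or is a reduced smooth point of $D$. Let $V_\xi\subset V$ be the space of sections vanishing on $\xi$. For $f\in V_\xi$, let $Z_\xi(f)$ be the union of those connected components of the zero scheme of $f$ that meet $\xi\cup D$ or are not reduced points. Put $V_\xi^\circ:=\{f:Z_\xi(f)=\xi\}$. We say that $f$ is \emph{tame} if $Z_\xi(f)$ is finite and $V\to H^0(E|_{Z_\xi(f)})$ is onto.

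\begin{lemma}\label{lem:gen}
Let $\xi$ be admissible.

1. The set $V_\xi^\circ$ is Zariski-open and dense in $V_\xi$. Away from a subset of codimension $2$ in $V_\xi$, the scheme $Z_\xi(f)$ of a section $f\notin V_\xi^\circ$ is obtained from $\xi$ by exactly one of the following operations: adding a double point in $T$; adding a reduced smooth point of $D$; increasing by one the length of a component, which remains curvilinear and is transverse to $D$ if it meets $D$.

2. The sections that are not tame lie in a closed cone of codimension greater than $k+3$ in $V_\xi$.
\end{lemma}

\begin{proof}
All the conditions below concern jets at few enough points to be independent, by jet ampleness.

1. A multiple root at a variable point of $X\setminus\xi$ imposes $(n+1)-n=1$ condition. A root at a variable point of $D\setminus\xi$ imposes $n-(n-1)=1$ condition. Near a component of $\xi$ with ideal $(z_1^m,z_2,\ldots,z_n)$, the zero scheme differs from $\xi$ if and only if the matrix of coefficients of $z_1^m,z_2,\ldots,z_n$ in $f$ is singular. This is again one condition. In each case, the general jet satisfying the condition is as stated. Any further degeneration imposes a second condition.

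2. Put $a:=k+4+8nr$. A germ has a zero of multiplicity greater than $a^n$, possibly non-isolated, if and only if $\dim\mathcal O/((f)+\mathfrak m^{a^n+1})>a^n$. This defines a closed cone in the space of $a^n$-jets vanishing at the origin. The cone meets the span of the germs $(z_1^l,\ldots,z_n^l)$, $1\leq l\leq a$, only in $0$, so its codimension is at least $a$. Hence such a root occurs in codimension at least $a$ in $V_\xi$ if it lies off $\xi$, and at least $a-8nr=k+4$ if it lies on $\xi$. Having $k+4$ points of $Z_\xi(f)$ off $\xi$ imposes $k+4$ conditions. For all other $f$, the length of $Z_\xi(f)$ is at most $(k+3+8r)a^n\leq d$, so $f$ is tame.
\end{proof}

The count in part 1 also shows that one can prescribe $\lfloor(d-1)/2\rfloor$ roots of a section in $\cU$. Thus $N\geq(d-2)/2$, which exceeds every lower bound on $N$ needed below.

Let $\xi_1,\ldots,\xi_s$ be the components of $\xi$. Let $B_i$ be a small neighbourhood of $\xi_i$ in the Hilbert scheme of $X$, and let $B_i^\circ\subset B_i$ consist of the reduced subschemes of $T$. Put $B:=\prod B_i$ and $B^\circ:=\prod B_i^\circ$. The spaces $V_b$ form a vector bundle $\cV_B\to B$. We write $\cU_B:=\{(b,f)\in\cV_B:f\in\cU\}$.

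\begin{lemma}\label{lem:prod}
Let $f\in V_\xi$ be tame, and let $\zeta_1,\zeta_2,\ldots$ be the components of $Z_\xi(f)$, with $\zeta_i\supset\xi_i$ for $i\leq s$. Following these components defines a submersion from a neighbourhood of $f$ in $V$ to a product of Hilbert schemes. Near $(\xi,f)$, we have compatible analytic isomorphisms
\[
\cV_B\simeq I_1\times\cdots\times I_s\times I',\qquad\cU_B\simeq Y_1\times\cdots\times Y_s\times Y'.
\]
Here $I_i$ is a neighbourhood of $(\xi_i,\zeta_i)$ in the space of pairs $b_i\subset\zeta$. It is smooth, and $Y_i\subset I_i$ is the connected open set where $\zeta$ is reduced and contained in $T$.
\end{lemma}

\begin{proof}
A finite complete intersection $\zeta_i$ is a smooth point of the Hilbert scheme, with tangent space $H^0(E|_{\zeta_i})$. The differential of our map is, up to sign, the restriction of sections, which is onto by tameness. Both $\cV_B$ and $\cU_B$ are pulled back from the product of Hilbert schemes, and this gives the decompositions. Finally, $I_i$ is smooth because $\cV_B$ is, and $Y_i$ is the complement of a proper analytic subset.
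\end{proof}

\subsection{Relations between meridians}\label{sec:rel}
Let $\xi$ be admissible and connected, of length $m$, and let $f\in V_\xi^\circ$. Choose coordinates in which $\xi$ lies on the disc $\Delta=\{z_2=\cdots=z_n=0\}$, with $D=\{z_1=0\}$ if $\xi\subset D$. For a suitable basis of neighbourhoods $B$, the set $B^\circ$ is homotopy equivalent to the unordered configuration space $C_m(\Delta\setminus D)$. Its fundamental group is $\Br_m$ if $\xi\subset T$, and $\Z$ if $\xi\subset D$.

By Lemma \ref{lem:prod}, a path from $f_0$ to a neighbourhood of $f$ gives a homomorphism $\pi_1(B^\circ)\to G$. We call its image a \emph{cluster group}, of size $m$ in the first case and of boundary type in the second. A cluster group of size $2$ is generated by a half-twist, and one of boundary type by a boundary loop. If $\xi$ has several components, we obtain several commuting cluster groups, which we call \emph{simultaneous}.

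Let $\tilde\cN$ be the preimage of $\cN$ in the universal covering $\tilde T$ of $T$. The group $G$ acts on $\tilde\cN$ through $\bar G$. For $S\subset\cN$, let $G_S$ be the subgroup fixing every point over $S$. It contains $P_S$, $K_S$ and $H_S$ as normal subgroups. A \emph{marking} is a subset $x\subset\tilde\cN$ that projects injectively to $\cN$, and we use the same letter for its projection. A cluster group of size $m$, together with a lift of $\xi$ to $\tilde T$, determines a marking of size $m$. In this section, $S$ has at most $5r$ elements.

\begin{lemma}\label{lem:mark}
Any markings with disjoint projections and of total size at most $8r$ are the markings of simultaneous cluster groups. Two cluster groups of size at most $4$ with the same marking $x$, avoiding $S$, are conjugate under $G_{S\cup x}$. Two boundary loops around the same component of $D$, avoiding $S$, are conjugate under $G_S$.
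\end{lemma}

\begin{proof}
The space of sections in $\cU$ with an ordered marking of size $t\leq8r$ is the complement of a hypersurface in a vector bundle. The base is the connected space of $t$-tuples in $\tilde T$ with distinct projections. Hence $G$ is transitive on ordered markings of size $t$, and the first claim follows by conjugation.

In the same way, the space of data consisting of a curvilinear scheme $\xi$ of length $m$ at a point of $\tilde T$, a section $f\in V_\xi^\circ$ and an ordered marking of $|S|$ further roots is connected. So the two cluster groups are conjugate by an element of $G_S$ that preserves $x$. After multiplying by an element of the cluster group, it fixes $x$ pointwise. The last claim is proved in the same way.
\end{proof}

The conjugations above identify the homomorphisms $\Br_m\to G$ up to inner automorphisms of $\Br_m$.

\begin{lemma}\label{lem:stab}
Let $\Lambda$ be a cluster group of size $m\leq3$ or of boundary type, with set of roots $x$ disjoint from $S$. Then $G_{S\cup x}$ is generated by elements that centralise $\Lambda$ and by pure braids in groups $\Lambda'\supset\Lambda$ involving one more root, not in $S$. Here $\Lambda'$ is a cluster group of size $m+1$ or, in the boundary case, the image of $\pi_1(C_2(\Delta\setminus D))$.
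\end{lemma}

\begin{proof}
Let $\Lambda$ be defined by $\xi_1$ and $f$, and let $\xi$ be the union of $\xi_1$ and of the roots of $f$ corresponding to $S$. The covering of $\cU$ that labels the roots in $S\cup x$ maps to an ordered configuration space of $T$ by a smooth surjection with connected fibres. By \cite[Lemma 1.5]{No}, the kernel $G_{S\cup x}$ of the induced map on $\pi_1$ is the image of $\pi_1(V_b\cap\cU)$ for general $b$. We take $b$ close to $\xi$.

Let $\ell\subset V_\xi$ be a general affine line passing near $f$. Its direction lies in $V_\xi^\circ$, and its finitely many points outside $V_\xi^\circ$ are as in Lemma \ref{lem:gen}. Let $\ell_b\subset V_b$ be a general line close to $\ell$. By Zariski's theorem, $\pi_1(\ell_b\cap\cU)$ surjects onto $\pi_1(V_b\cap\cU)$. The points of $\ell_b\setminus\cU$ lie in small discs near the special points of $\ell$. So $G_{S\cup x}$ is generated by loops in these discs, joined to the base point by paths that follow $\ell\cap V_\xi^\circ$. Such paths transport $\Lambda$ to itself.

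Now apply Lemma \ref{lem:prod} at a special point. If $\xi_1$ is not enlarged there, the loops in the disc are constant in the factor $Y_1=B_1^\circ$, so they centralise $\Lambda$. If $\xi_1$ is enlarged, they are braids of the enlarged cluster in which the strands $b_1$ do not move.
\end{proof}

\begin{lemma}\label{lem:rel}
1. The image $\mu\in G$ of $[\sigma_1^2,\sigma_2^2]\in\Br_3$ is the same for all cluster groups of size $3$. In particular, it is central.

2. The square of a half-twist with roots $x$ commutes with $G_x$ modulo $\mu$.

3. A cluster group as in Lemma \ref{lem:stab} commutes with $G_{S\cup x}$ modulo $P_S$.
\end{lemma}

\begin{proof}
1. We first show that $\mu$ centralises any cluster group of size $4$ in which it is formed. Let $\mathcal Q$ be the space of pairs of quadratic polynomials on $\C^2$ with exactly four common zeros, and let $\mathcal Q'\to\mathcal Q$ be the covering that orders the zeros. An affine transformation takes the first three zeros to $(0,0)$, $(1,0)$ and $(0,1)$. The fourth is then any point off the three lines joining them. Each equation has the form $a(z_1^2-z_1)+b(z_2^2-z_2)+cz_1z_2$, where $c$ is determined by $a$, $b$ and the fourth zero. Hence
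\[
\mathcal Q'\simeq\mathrm{Aff}_2(\C)\times\big(\C^2\setminus\text{three general lines}\big)\times\GL_2(\C),
\]
and $\pi_1(\mathcal Q')$ is abelian.

Taking leading forms maps $\mathcal Q$ to the space of pairs of coprime binary quadratic forms. This space is homogeneous under $\GL_2\times\GL_2$, so the map is a fibre bundle. Let $\mathcal Q_0$ be the fibre over $(z_1^2,z_2^2)$. As for any fibration, the kernel of $\pi_1(\mathcal Q_0)\to\pi_1(\mathcal Q)$ is central. Therefore the commutator of two loops in $\mathcal Q_0$ that do not permute the zeros is central in $\pi_1(\mathcal Q_0)$.

By rescaling, $\mathcal Q_0$ is homotopy equivalent to its intersection with a small ball around $(z_1^2,z_2^2)$. A general section vanishing on the scheme $(z_1^2,z_2^2,z_3,\ldots,z_n)$ has this scheme as a component, and its other roots are simple and lie in $T$. Lemma \ref{lem:prod} thus gives a homomorphism $\pi_1(\mathcal Q_0)\to G$. The subfamily
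\[
(z_1^2+\varepsilon z_2,\ z_2^2+a+bz_1+cz_2)
\]
is a versal deformation of a curvilinear point of length $4$. So the homomorphism $\Br_4\to G$ of some cluster group factors through $\pi_1(\mathcal Q_0)$. This proves the claim for that cluster group, and for all others by conjugation.

By Lemma \ref{lem:stab}, the element $\mu$ of a cluster group with marking $x$ now commutes with $G_x$. By Lemma \ref{lem:mark}, it depends only on $x$. Any marking of size $4$ belongs to a cluster group, and the elements $\mu$ of its four triples are conjugate in that group, hence equal. Any two markings of size $3$ are joined by a sequence of such replacements of one point, so $\mu$ is independent of $x$.

2. The pure braid group on three strands is generated by $\sigma_1^2$, $\sigma_2^2$ and its centre. It therefore becomes abelian modulo $\mu$. Apply Lemma \ref{lem:stab}.

3. Pure braids in a disc are products of squares of half-twists and their inverses. Pure braids on two strands in a punctured disc commute modulo such squares. Apply Lemma \ref{lem:stab} again.
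\end{proof}

\subsection{Smooth sections}

\begin{lemma}\label{lem:fib}
The map $\cS\to\cC_N$ is a Serre fibration with fibre weakly equivalent to $\Phi$. At every base point, $\pi_1(\Phi)$ is canonically isomorphic to $\pi_2(X^{E-TX})$. The kernel $Z$ of $\bar G\to\Gamma\wreath\sym_N$ is central and finitely generated.
\end{lemma}

\begin{proof}
The first claim follows from isotopy extension and from linearising sections near their roots. Let $S^E$ be the fibrewise one-point compactification of $E$. Sending a unit vector to the ray it spans maps the sphere bundle of $E$ to the bundle of paths from $0$ to $\infty$ in $\Omega^\infty\Sigma^\infty S^E$. On fibres, this is the map $S^{2n-1}\to\Omega^\infty\Sigma^\infty S^{2n-1}$. It is bijective on $\pi_i$ for $i\leq2n+1$, by Freudenthal's theorem and, for $n=2$, because $\pi_5(S^3)$ is the group of order $2$ generated by $\eta^2$. As $X_0$ has real dimension $2n$, this replacement does not change $\pi_1(\Phi)$.

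The new section space is a torsor under the space of sections of $\Omega^{\infty+1}\Sigma^\infty S^E$ that are trivial on $\partial X_0$. By Atiyah duality \cite{CJ}, the latter space is $\Omega^{\infty+1}X_0^{E-TX}$. Hence $\pi_1(\Phi)=\pi_2(X_0^{E-TX})=\pi_2(X^{E-TX})$. This identification involves no choice, so $\bar G$ acts trivially on $\pi_1(\Phi)$. Finally, $Z$ is the image of $\pi_1(\Phi)$.
\end{proof}

For the rest of this section, we make the condition on differentials open. Fix Hermitian metrics. Let $\cA$ be the set of real linear maps $A=A'+A'':T_xX\to E_x$ whose complex linear part $A'$ is invertible and satisfies $\|A'^{-1}A''\|<1$. It deformation retracts onto the complex linear isomorphisms. By the fibration of Lemma \ref{lem:fib}, allowing differentials in $\cA$ does not change the weak homotopy type of $\cS$.

More generally, let $W$ be a compact connected almost complex manifold of real dimension $2n$, with a complex bundle of rank $n$ and a nowhere zero section $c$ near $\partial W$. Let $\cS(W)$ be the space of extensions of $c$ whose differentials at the roots lie in $\cA$. Their number of roots is the relative Euler number $N(W)$. Let $\cF(W)$ be the space of \emph{formal solutions}: pairs $(f,A)$ of a section and a field of real linear maps, equal to the $1$-jet of $c$ near $\partial W$, with $A\in\cA$ wherever $f=0$. These are the sections of a bundle whose fibre is equivalent to the join $S^{2n-1}*\GL_n(\C)$. This join is $2n$-connected, so $\cF(W)$ is connected.

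\begin{lemma}\label{lem:scan}
If $\partial W$ has at least two components and $N(W)\geq3q+6$, then the jet map $\cS(W)\to\cF(W)$ is an isomorphism on $H_q(-;\Z)$.
\end{lemma}

\begin{proof}
\emph{Step 1: stability.} An \emph{elementary extension} $W\subset W_+$ at a boundary component $\partial_0$ attaches a collar along a compact codimension $0$ part of $\partial_0$, with a fixed section that extends $c$ and has exactly one root. It gives an inclusion $\cS(W)\to\cS(W_+)$. Collars without roots induce weak equivalences. On a full collar, the sections with one root and prescribed values at one end form a connected space, since $\cA$ is connected and $S^{2n-1}$ is simply connected. Therefore:
\begin{itemize}
\item[$(*)$] two elementary extensions at the same boundary component have the same kernel in homology if they have the same source, and the same image if they have the same target.
\end{itemize}
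Put $R_q(W):=H_q(\cS(W_+),\cS(W))$. We prove by induction on $q$ that $R_q(W)=0$ for all $W$ with $N(W)\geq3q+3$. For the moment, assume only that $N(W)\geq3q+2$.

Resolve $\cS(W)$ and $\cS(W_+)$ by the semi-simplicial spaces whose $p$-simplices are sections with $p+1$ distinct ordered roots. The fibres of the augmentations are complexes of injective words, which are at least $(N(W)-2)$-connected \cite{Fa}. The spaces of $p$-simplices fibre over connected spaces of framed configurations, which are equivalent for $W$ and $W_+$. The pair of fibres is an elementary extension for $W$ minus $p+1$ balls. By induction, the terms with $p\geq1$ of the spectral sequence vanish in total degree $q$. Using induction once more for $p=0$, we see that $R_q(W)$ is a quotient of $R_q(W')$, where $W'$ is $W$ minus a ball around one root.

Join the new boundary sphere to $\partial_0$ by an arc, continued across the collar so as to miss its root. Filter $\cS(W')$ and $\cS(W'_+)$ by the number $p$ of roots on the arc. The $p$-th stratum has codimension $p(2n-1)$. Up to weak equivalence, it fibres over a space of sections on a tube around the arc, and the pair of fibres is an elementary extension with Euler number $N(W)-1-p$. By the Thom isomorphism and induction, the strata with $p\geq1$ contribute nothing in degrees at most $q$. For $p=0$, the base is connected. Hence, if $W''$ is $W'$ minus the tube, the map
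\[
R_q(W'')\longrightarrow R_q(W)
\]
is onto.

The inclusions $W''\subset W$ and $W''_+\subset W_+$ are themselves elementary extensions at $\partial_0$. Let $\partial$ denote the connecting homomorphism of a pair. By the first half of $(*)$, the displayed map takes values in $\ker\partial$. By the second half, it vanishes on $\ker\partial$. If $N(W)\geq3q+3$, we can apply the construction to $W''$ as well, and we find that $R_q(W'')=\ker\partial$. Hence $R_q(W)=0$.

\emph{Step 2: free boundary.} Suppose that no condition is imposed along some component of the boundary. Then the jet map is a weak equivalence. We deduce this from Gromov's theorem that an open relation, invariant under diffeomorphisms of an open manifold, satisfies the relative parametric $h$-principle \cite[Section 7.2]{EM}.

To obtain an invariant relation, consider pairs $(\lambda,f)$, where $\lambda:TW\to TW$ is a fibrewise real isomorphism covering some map $u$, and $f$ is a section of $u^*E$ with $df\circ\lambda^{-1}\in\cA$ at its zeros. Gromov's theorem applies to these pairs. Forgetting $f$ is a Serre fibration, for genuine and for formal solutions. Indeed, to lift a homotopy of $\lambda$, transport $f$ by a connection, and correct its differentials at the zeros by a path of real linear automorphisms of the bundle. Passing to the fibres over $\lambda=\mathrm{id}$ gives the claim.

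\emph{Step 3: fixed boundary.} Attach a collar $\partial_0\times[0,1]$ to $W$. Let $\Psi$ be the space of solutions on this collar with both ends free, and let $\Psi'$ be the space of solutions on the enlarged manifold with the outer end free. By Step 2, the homotopy fibre of the restriction $\Psi'\to\Psi$ is $\cF(W)$.

Cover $\Psi$ by the open sets $O_s$, $0<s<1$, of sections without roots on $\partial_0\times\{s\}$. Let $O$ be a finite intersection of these sets, with least index $s$. Both $O$ and its preimage in $\Psi'$ fibre over the same space of sections on $\partial_0\times[s,1]$. The fibre for $O$ is weakly contractible by Step 2. The fibre for its preimage is $\cS(W\cup\partial_0\times[0,s])$, which is therefore the homotopy fibre of $\Psi'\to\Psi$ over $O$. Inclusions between intersections act on these fibres by gluing collars, that is, by compositions of weak equivalences and elementary extensions.

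Now perform an infinite sequence of elementary extensions at a second boundary component, and pass to mapping telescopes. By Step 1, all the maps between homotopy fibres become homology equivalences. By the local criterion for homology fibrations \cite[Proposition 4]{MS}, applied to the nerve of the cover, each of these fibres maps by a homology equivalence to the global homotopy fibre. Thus the telescope of the spaces $\cS(W)$ is homology equivalent to that of the spaces $\cF(W)$. Elementary extensions are weak equivalences on $\cF$. By Step 1, they are isomorphisms on $H_q(\cS(W))$ when $N(W)\geq3q+6$. The result follows.
\end{proof}

\subsection{Proofs of Propositions \ref{prop:A} and \ref{prop:B}}\label{sec:AB}
Let $\cU^{(t)}$ and $\cS^{(t)}$ be the coverings of $\cU$ and $\cS$ obtained by choosing $t$ distinct ordered roots. They map to the space $\cC^{(t)}$ of $t$-tuples in $\Fr$ over distinct points of $T$. The space $\cU^{(t)}$ is the complement of a hypersurface in an affine bundle over $\cC^{(t)}$.

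\begin{lemma}\label{lem:hom}
Let $2\leq t\leq5r$, and let $L$ be a local system on $\cC^{(t)}$. Then $H^q(\cS^{(t)},\cU^{(t)};L)=0$ for $q\leq k+1$.
\end{lemma}

\begin{proof}
Fix $a=(a_1,\ldots,a_t)\in\cC^{(t)}$, and view each $a_i$ as a $1$-jet with value $0$. Let $\cU_a$ and $\cS_a$ be the fibres over $a$. Let $\cF_a$ be the space of formal solutions on $X$ that take the values $a_i$ and satisfy $f\neq0$ on $D$.

Aumonier's theorem \cite[Theorem 1.1]{Au} states the following. If $\Sigma\subset J^1E$ is closed algebraic of codimension at least $n+1$, then the jet map, from holomorphic sections whose jets avoid $\Sigma$ to continuous sections of $J^1E\setminus\Sigma$, is an isomorphism on integral homology in degrees less than $(d-1)/2$.

Take for $\Sigma$ the set of jets of multiple roots and of roots on $D$, together with any subset of $\{a_1,\ldots,a_t\}$. On both sides, the sections with jet $a_i$ form a closed submanifold of complex codimension $n^2+n$, with compatible normal bundles. By the Gysin sequence and the five lemma, we can impose the jets $a_i$ one at a time, losing at most $2(n^2+n)+1$ degrees each time. Hence $\cU_a\to\cF_a$ is a homology isomorphism in degrees at most $k+1$.

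Next, let $W$ be the complement in $X$ of an open regular neighbourhood of $D$ and of small balls around the $t$ points. Pushing the other roots into $W$ does not change the weak homotopy type of $\cS_a$. Both $\cS_a$ and $\cF_a$ then fibre, up to weak equivalence, over the space of nowhere zero sections on $D$, with fibres $\cS(W)$ and $\cF(W)$. By Lemma \ref{lem:scan}, the map $\cS_a\to\cF_a$ is also a homology isomorphism in degrees at most $k+1$. Thus $H_q(\cS_a,\cU_a)=0$ for $q\leq k+1$.

Finally, stratify $\cC^{(t)}$ by smooth subvarieties over which $\cU^{(t)}$ is a fibre bundle \cite{Ve}. Over each stratum, the required vanishing follows from the Serre spectral sequence. Since $\cU^{(t)}\to\cC^{(t)}$ is a submersion and $\cS^{(t)}\to\cC^{(t)}$ is a fibration, the Gysin sequences of the strata give the result.
\end{proof}

\begin{remark}\label{rem:conn}
The space of nowhere zero sections on $D$ is connected, since $D$ has real dimension $2n-2$. Hence Lemma \ref{lem:scan} in degree $0$ shows that $\cS$ remains connected if we prescribe the positions of at most $8r$ roots, or the whole section on small disjoint polydiscs containing them. If necessary, one first chooses two more roots, in order to have two boundary components.
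\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:A}]
By Lemma \ref{lem:hom}, the space $\cS^{(3)}$ is connected and $H_1(\cU^{(3)})\to H_1(\cS^{(3)})$ is onto.

We claim that the image of $G$ in $\Gamma\wreath\sym_N$ contains the commutator subgroup. By Lemma \ref{lem:mark}, it surjects onto $\sym_N$. The map $\pi_1(\cU^{(3)})\to\pi_1(\cC^{(3)})=\Gamma^3$ is onto. The commutator of a lift of $(\gamma,1,1)$ with a half-twist on the first two roots has image $(\gamma,\gamma',1,\ldots,1)$, where $\gamma'$ is conjugate to $\gamma^{-1}$. Commutators of such elements, for two pairs with one root in common, generate $[\Gamma,\Gamma]$ in a single coordinate. So the image contains the kernel of $\Gamma^N\to\Gamma^{\mathrm{ab}}$, and the claim follows.

Let $G'$ be the image of $\pi_1(\cU^{(3)})$ in $\pi_1(\cS^{(3)})$. By the claim, $G'Z$ contains the commutator subgroup of $\pi_1(\cS^{(3)})$. It is therefore the whole group, by the surjectivity on $H_1$. Since $Z$ is central, $G'$ itself contains the commutator subgroup, and so it is the whole group too. As $G$ surjects onto $\sym_N$, it surjects onto $\bar G$.

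The kernel of $G\to\bar G$ lies in $G_\cN$, and $G_\cN\supset P_\varnothing\supset\langle\mu\rangle$. By part 3 of Lemma \ref{lem:rel}, $G_\cN$ commutes with every meridian modulo $P_\varnothing$, so $G_\cN/P_\varnothing$ is abelian. By part 2, so is $P_\varnothing/\langle\mu\rangle$. Thus $G_\cN$ is solvable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:B}]
Put $t:=5r$ and base $\cU^{(t)}$ at $(f_0,S)$. The map $\pi_1(\cU^{(t)})\to\pi_1(\cC^{(t)})$ is onto. Its kernel is generated by the meridians of the hypersurface removed from the affine bundle, so it is $H_S$. Thus $L:=M_{H_S}$ is a local system on $\cC^{(t)}$. By the minimality of $j$, the Serre spectral sequence gives
\[
H^{j+1}(\cS^{(t)},\cU^{(t)};L)=\mathrm{Hom}_{\pi_1(\cU^{(t)})}(M,L).
\]
This group vanishes by Lemma \ref{lem:hom} and contains the quotient map. Hence $L=0$.
\end{proof}

\subsection{Simultaneous collisions}\label{sec:nil}
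Let $\xi$ be an admissible scheme consisting of components $\xi_1,\ldots,\xi_r$, each of length $2$ or $3$ or lying on $D$, and of at most $5r$ reduced points of $T$. A section in $V_\xi^\circ$ and a path to $f_0$ give simultaneous cluster groups $\Lambda_1,\ldots,\Lambda_r$, with sets of roots $x_1,\ldots,x_r$. Let $S\subset\cN$ correspond to the remaining points of $\xi$, and put
\[
\Pi:=\Lambda_1\cdots\Lambda_r\cdot G_{S\cup x_1\cup\cdots\cup x_r}\subset G_S.
\]
The aim of this section is the following statement.

\begin{lemma}\label{lem:nil}
Let $L$ be a quotient of the $\Pi$-module $M$. For each $i$, let $\tau_i$ be an element of the augmentation ideal of $\Z[\Lambda_i]$ whose action on $L$ commutes with $\Pi$. Then $\tau_1\cdots\tau_r$ is nilpotent on $L$.
\end{lemma}

\subsubsection{Products}
We begin with the mechanism that produces nilpotence.

\begin{lemma}\label{lem:kun}
Let $Y\to Y_1\times\cdots\times Y_s$ be a fibration over a connected base, and let $L$ be a local system on $Y$ with commuting endomorphisms $\tau_1,\ldots,\tau_s$. Assume that for each $i$ there is a connected space $C_i\to Y_i$ such that the pullback of $Y$ to $C_i$ is a product $C_i\times Y^{(i)}$, compatibly with the maps to the other $Y_l$. Assume that $\tau_i$ acts on this product as an element of the augmentation ideal of $\Z[\pi_1(C_i)]$. Then a power of $\tau_1\cdots\tau_s$, with exponent depending only on $s$, annihilates $H^q(Y;L)$ for all $q<s$.
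\end{lemma}

\begin{proof}
We use induction on $s$ and the spectral sequence with terms $H^a(Y_1;H^b(Y^{(1)};L))$, where $a+b<s$. If $a=0$, the term consists of classes invariant under $\pi_1(C_1)$, so $\tau_1$ annihilates it. If $a\geq1$, then $b<s-1$ and a power of $\tau_2\cdots\tau_s$ annihilates it.
\end{proof}

\subsubsection{Moving a few roots}
In the next lemma, $B$ is a neighbourhood of any admissible scheme, and $\pi:\cU_B\to B$ is the projection. For a local system $L$ on $\cU_B$, let $\cK$ be its derived direct image on the projective bundle $\PP(\cV_B)$. It is weakly constructible with respect to any Whitney stratification in which $\PP(\cU_B)$ is a stratum.

\begin{lemma}\label{lem:lef}
1. Let $b\in B$, and let $\Theta\subset\PP(V_b)$ be any linear subspace of dimension $k+3$. Then $(R^q\pi_*L)_b\simeq H^q(\Theta;\cK)$ for $q\leq k+2$.

2. The sheaves $R^q\pi_*L$ are locally constant on $B^\circ$ for $q\leq k+2$.
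\end{lemma}

\begin{proof}
1. By proper base change, the stalk is $H^q(\PP(V_b);\cK)$. The complex $\cK$ has locally constant cohomology in non-negative degrees on $\PP(\cU_B)$, and its costalks along the complement vanish. So it lies in ${}^pD^{\geq\dim\PP(\cV_B)}$ for the middle perversity. Restriction to a smooth hypersurface lowers this bound by at most $1$. On a Stein manifold, a complex in ${}^pD^{\geq l}$ has no compactly supported cohomology in degrees less than $l$. Both facts hold for weakly constructible complexes \cite[Section 10.2 and Theorem 10.3.8]{KS}. For a flag of linear subspaces $\Theta_l$ of dimension $l$, going from $\Theta$ to $\PP(V_b)$, we get $H^q_c(\Theta_l\setminus\Theta_{l-1};\cK)=0$ for $q<l$. The claim follows.

2. Let $b\in B^\circ$, and apply Lemma \ref{lem:prod} to the reduced scheme $b$. In local coordinates, translations trivialise each pair $(I_i,Y_i)$ over the position of the $i$-th point of $b$. So the pair $(\cV_B,\cU_B)$ is analytically trivial over $B$ near every tame point of $V_b$. The canonical Whitney stratification \cite{Ts} is a local analytic invariant, compatible with smooth maps. Hence its strata in $\PP(\cV_B)$ map submersively to $B$ at these points.

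By Lemma \ref{lem:gen}, a general $\Theta\subset\PP(V_b)$ consists of tame points, and it is transverse to the strata of the fibre. Extend it to a subbundle over a small neighbourhood of $b$. The subbundle is transverse to the strata, and the induced strata map submersively to $B$. By Thom's first isotopy lemma, the groups $H^q(\Theta_{b'};\cK)$ form a local system. We conclude by part 1.
\end{proof}

We return to the scheme $\xi$ of Lemma \ref{lem:nil}, and let $t$ be its length. Let $\cU^{[t]}$ and $\cS^{[t]}$ be the spaces of sections with an unordered set of $t$ roots. They map to the configuration space $C_t(T)$, in which $B^\circ$ is open. The preimages of $B^\circ$ are $\cU_B$ and a space $\cS_B$, which is connected by Remark \ref{rem:conn}.

A loop in $\cS_B$ can be corrected by an element of $\Lambda_1\cdots\Lambda_r$ so that it fixes all lifts of the chosen roots. By Proposition \ref{prop:A}, the image of $\pi_1(\cS_B)$ in $\bar G$ is therefore the image of $\Pi$. So the module $L$ of Lemma \ref{lem:nil} is a local system on $\cS_B$, and the $\tau_i$ are endomorphisms of it.

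\begin{lemma}\label{lem:loc}
We have $H^{j+1}(\cS_B,\cU_B;L)=\mathrm{Hom}_\Pi(M,L)$.
\end{lemma}

\begin{proof}
Replace $\cU^{[t]}\to\cS^{[t]}$ by a fibration $\cU'\to\cS^{[t]}$ with fibre $F$. The composite $\pi':\cU'\to C_t(T)$ is a fibration as well. Let $\cU'_B$ be the preimage of $B^\circ$. The statement holds for $\cU'_B$ in place of $\cU_B$, by the Serre spectral sequence. So it suffices to show that $\cU_B\to\cU'_B$ is an isomorphism on $H^q(-;L)$ for $q\leq k+1$. The module $L$ is a direct summand of the restriction to $\Pi$ of the module coinduced from $\Pi$ to $G$. We may therefore assume that $L$ is defined on all of $\cU^{[t]}$.

Let $\mathcal E$ be the cone of $R\pi'_*L\to R\pi_*L$. By Lemma \ref{lem:lef}, its cohomology sheaves are locally constant in degrees at most $k+1$. The equivalence $\cU^{[t]}\to\cU'$ remains an equivalence after pulling back to the universal covering of $C_t(T)$. So the pullback of $\mathcal E$ to this covering has no cohomology. If the lowest non-zero cohomology sheaf of $\mathcal E$ were locally constant, it would have a non-zero section there, which is impossible. Hence the cohomology sheaves of $\mathcal E$ vanish in degrees at most $k+1$. Restricting to $B^\circ$ gives the result.
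\end{proof}

\subsubsection{Proof of Lemma \ref{lem:nil}}
Put $\tau:=\tau_1\cdots\tau_r$. We show that $\tau$ is nilpotent on $H^j(\cU_B;L)$ and on $H^{j+1}(\cS_B;L)$. By the exact sequence of the pair and Lemma \ref{lem:loc}, it is then nilpotent on $\mathrm{Hom}_\Pi(M,L)$. Applying this to the quotient map proves the lemma.

\emph{The holomorphic side.} Shrinking $B$ towards $\xi$ does not change the homotopy type of $B^\circ$. By part 2 of Lemma \ref{lem:lef} and the Leray spectral sequence, it does not change $H^j(\cU_B;L)$ either. By part 1, we obtain
\[
H^j(\cU_B;L)=(R^j\pi_*L)_\xi=H^j(\Theta;\cK),
\]
where $\Theta\subset\PP(V_\xi)$ can be chosen to consist of tame points.

By Lemma \ref{lem:prod}, the stalk of $\mathcal H^q(\cK)$ at a point of $\Theta$ is a direct limit of groups
\[
H^q(Y_1\times\cdots\times Y_r\times Y'';L),
\]
where $Y''$ is connected and collects the other factors and the scalars $\C^\star$. Each of the neighbourhoods involved contains a point of $V_\xi^\circ$. Near such a point, $I_i\to B_i$ is an isomorphism, so a small copy $C_i$ of $B_i^\circ$ embeds in $Y_i$. Since $V_\xi^\circ$ is connected, the homomorphism $\pi_1(C_i)\to\Pi$ is conjugate in $\Pi$ to the one defining $\Lambda_i$. As $\tau_i$ commutes with $\Pi$, Lemma \ref{lem:kun} applies. Thus a fixed power of $\tau$ annihilates the sheaves $\mathcal H^q(\cK)|_\Theta$ for $q<r$. Since $j<r$, the hypercohomology spectral sequence shows that $\tau$ is nilpotent on $H^j(\Theta;\cK)$.

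\emph{The smooth side.} Let $f\in V_\xi^\circ$ be the section defining the groups $\Lambda_i$. Choose disjoint closed coordinate polydiscs $Q_i$ around the $\xi_i$ that contain no other root of $f$, and let $\Delta_i\subset Q_i$ be the central disc. Let $C_i\subset B_i^\circ$ be the space of configurations in a very small concentric subdisc of $\Delta_i$, away from $D$. The map $\cS_B\to B^\circ$ is a fibration, so we may replace $\cS_B$ by the preimage of $C_1\times\cdots\times C_r$, keeping the remaining points of $\xi$ fixed.

For $I\subset\{1,\ldots,r\}$, let $O_I$ be the open set where none of the other $N-t$ roots lies on $\bigcup_{i\in I}\Delta_i$. Outside the union of the $O_I$ with $|I|=k+2$, at least $r-k-1=k+1$ discs contain such a root. In the configuration space of all the roots, this is a condition of real codimension at least $2k+2$. By Lemma \ref{lem:fib}, restriction to this union is therefore injective on $H^{j+1}(-;L)$. We have $O_I\cap O_{I'}=O_{I\cup I'}$. By the Mayer--Vietoris spectral sequence, it suffices to show that $\tau$ is nilpotent on $H^q(O_I;L)$ for $|I|\geq k+2$ and $q\leq k+1$.

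Pushing the other roots away from the discs, we may replace $O_I$ by the subspace where they avoid $\bigcup_{i\in I}Q_i$. Restriction to these polydiscs is a fibration $O_I\to\prod_{i\in I}Y_i$, where $Y_i$ now denotes the space of sections on $Q_i$ whose roots form an element of $C_i$ and have complex linear invertible differentials. The space $Y_i$ is connected, because $\GL_n(\C)$ is connected, $S^{2n-1}$ is simply connected, and $Q_i$ retracts onto a union of arcs and of balls around the roots.

For $b\in C_i$, choose continuously a holomorphic section $f_b$ close to $f$ and vanishing on $b$. Let $\chi$ be a cut-off function equal to $1$ near $\xi_i$ and supported inside $Q_i$. The sections $f+\chi\cdot(f_b-f)$ define a map $C_i\to Y_i$. They all agree near $\partial Q_i$, so cutting and pasting identifies the pullback of $O_I$ to $C_i$ with a product. The other factor of this product is connected by Remark \ref{rem:conn}. Removing the cut-off by a linear homotopy then shows that the loops of $C_i$ represent $\Lambda_i$, up to conjugation in $\Pi$. Hence Lemma \ref{lem:kun} applies with $s=|I|>q$, and the proof is complete. \hfill$\qed$

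\subsection{Proof of Proposition \ref{prop:C}}\label{sec:C}
We pass successively to the coinvariants of $M$ under $\mu$, $P_S$, $K_S$ and $H_S$, enlarging $S$ when needed.

\emph{Step 1: the element $\mu$.} Apply Lemma \ref{lem:nil} to $r$ cluster groups of size $3$, with $L=M$ and $\tau_i=1-\mu$. It shows that $1-\mu$ is nilpotent on $M$. Hence $M':=M_{\langle\mu\rangle}$ is non-zero.

\emph{Step 2: squares of half-twists.} The image of $P_\varnothing$ in $\bar G/\langle\mu\rangle$ is abelian by Lemma \ref{lem:rel}. It is finitely generated, because $Z$ is, and because $P_\varnothing$ maps into the $N$-th power of the cyclic group $\ker(\Gamma\to\pi_1(T))$. So its group ring $R$ is commutative and Noetherian. For $S\subset\cN$, let $\mathfrak a_S\subset R$ be the ideal generated by the elements $1-\sigma^2$, where $\sigma$ is a half-twist avoiding $S$.

By Lemmas \ref{lem:mark} and \ref{lem:rel}, the class of $\sigma^2$ in $R$ depends only on the marking of $\sigma$. Thus any $r$ half-twists $\sigma_i$ on disjoint pairs may be replaced by simultaneous ones, and Lemma \ref{lem:nil} shows that $\prod(1-\sigma_i^2)$ is nilpotent on $M'$.

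Let $\mathfrak p$ be a prime ideal containing the annihilator of $M'$. A maximal family of half-twists on disjoint pairs with $1-\sigma^2\notin\mathfrak p$ has fewer than $r$ members. If $S$ is the set of their roots, then $\mathfrak a_S\subset\mathfrak p$. Hence the product of the finitely many ideals $\mathfrak a_S$ with $|S|\leq2r$ lies in every such $\mathfrak p$, and a power of it annihilates $M'$. So $\mathfrak a_SM'\neq M'$ for one of these sets $S$. For this set, $M'':=M_{P_S}$ is non-zero.

\emph{Step 3: half-twists.} By Lemmas \ref{lem:mark} and \ref{lem:rel}, a cluster group of size $m\leq3$ that avoids $S$ acts on $M''$ through $\sym_m$. This action commutes with $G_{S\cup x}$ and depends only on the marking $x$. We distinguish two cases.

Suppose first that $2M''=M''$. For a half-twist $\sigma$ avoiding $S$, the operator $\tau=1-\sigma$ on $M''$ satisfies $\tau^2=2\tau$. By Lemma \ref{lem:nil}, a product of $r$ such operators on disjoint pairs is nilpotent. It is thus annihilated by a power of $2$, and so it is zero. Let $\theta$ be a non-zero product of such operators on disjoint pairs, with as many factors as possible; the empty product is allowed. Let $S'$ be the union of $S$ and of these pairs. Every half-twist $\sigma$ avoiding $S'$ commutes with $\theta$ and satisfies $\theta(1-\sigma)=0$. Hence $\theta$ factors through $M_{K_{S'}}$, which is therefore non-zero.

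Suppose now that $L:=M''/2M''$ is non-zero. For a cluster group of size $3$ avoiding $S$, let $c$ be a $3$-cycle and put $\tau=2-c-c^{-1}$. On $L$, this is an idempotent that commutes with the cluster group, and $1-c=(1-c)\tau$. By Lemma \ref{lem:nil}, a product of $r$ such operators on disjoint triples is zero. Choose $\theta$ and $S'$ as before. Then $\theta L$ is a non-zero quotient of $M$ as a $K_{S'}$-module, and the $3$-cycles of all cluster groups of size $3$ avoiding $S'$ act trivially on it. So two half-twists in such a cluster group act on $\theta L$ in the same way. By Lemma \ref{lem:mark}, all half-twists avoiding $S'$ then act by the same involution. An involution of a non-zero vector space over $\Z/2$ has non-zero coinvariants. Again $M_{K_{S'}}\neq0$.

In both cases $|S'|\leq5r$. From now on, we write $S$ for $S'$.

\emph{Step 4: boundary loops.} Put $L:=M_{K_S}$. By Lemma \ref{lem:mark}, the group $K_S$ is transitive on the points of $\tilde\cN$ that do not lie over $S$. So $G_S=K_S\,G_{S\cup\{x\}}$ for every root $x\notin S$. By Lemma \ref{lem:rel}, a boundary loop avoiding $S$ therefore commutes on $L$ with all of $G_S$. By Lemma \ref{lem:mark}, all such loops around a component $D_\alpha$ act by the same operator $\delta_\alpha$. Applying Lemma \ref{lem:nil} to $r$ points of $D_\alpha$, we see that $1-\delta_\alpha$ is nilpotent. Finitely many commuting unipotent operators on a non-zero module have non-zero coinvariants. Thus $M_{H_S}\neq0$. \hfill$\qed$

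\section{Proofs for Problem 2}

\subsection{Proof of Theorem \ref{thm:pi1}}
By Theorem \ref{thm:main} with $k=1$, we have $G=\bar G$. The diagonals of $T^N$ have real codimension at least $4$, so $\pi_2(\cC_N)=\pi_2(\Fr)^N$. The exact sequence is that of the fibration \eqref{eq:fib}, combined with Lemma \ref{lem:fib}. The same lemma gives the centrality of the kernel. The statement on the image was obtained in the proof of Proposition \ref{prop:A}. \hfill$\qed$

\subsection{Proof of Theorem \ref{thm:toric}}
Here $E$ is the sum of the line bundles defined by the $P_i$. By \cite{DR}, such a line bundle is $d$-jet ample when all edges of its polytope have length at least $d$. So Theorem \ref{thm:pi1} applies. We have $\Fr=(\C^\star)^n\times\GL_n(\C)$, hence $\Gamma=\Z^{n+1}$ and $\pi_2(\Fr)=0$.

\emph{The image.} Along a half-twist, the Jacobians at the two colliding roots each make half a turn. Along a boundary loop around $D_\alpha$, one root winds by $v_\alpha$. If $z_1$ is a local equation of $D_\alpha$, the Jacobian at that root is $z_1^{\kappa_\alpha}$ times a unit. The values of $(\mathrm{pos},\mathrm{jac},\mathrm{sgn},\rho)$ on these meridians are therefore
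\[
(0,1,1,0)\qquad\text{and}\qquad(v_\alpha,\kappa_\alpha,0,e_\alpha),
\]
where $e_\alpha$ is the standard basis vector of $\Z^m$. Hence the image of $G$ lies in $\mathcal G$.

The commutator subgroup $\mathcal W$ of $\Z^{n+1}\wreath\sym_N$ is the common kernel of $\mathrm{pos}$, $\mathrm{jac}$ and $\mathrm{sgn}$, and it is perfect. By Theorem \ref{thm:pi1}, the image of $[G,G]$ is thus $\mathcal W\times\{0\}$. The pair $(\mathrm{jac},\rho)$ identifies $\mathcal G/\mathcal W$ with $\Z\times\Z^m$, which is generated by the classes of the meridians. So $G\to\mathcal G$ is onto.

\emph{The kernel.} It is the kernel of $\rho$ on the subgroup $\pi_1(\Phi)=\pi_2(X^{E-TX})$ of $G$. For a loop in $\cS$, the integer $\rho_\alpha$ is the algebraic number of zeros on $(\text{disc})\times D_\alpha$ of any contraction of the loop in $C^\infty(X,E)$. For a loop in $\Phi$, this is the value on $D_\alpha$ of its primary difference class. That class is Poincar\'e dual, up to sign, to the image of the loop under the Hurewicz map
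\[
\pi_2(X^{E-TX})\longrightarrow H_2(X^{E-TX};\Z)=H_2(X;\Z).
\]
The $D_\alpha$ generate $H^2(X;\Z)$ and $H_2(X;\Z)$ is free. So the kernel of $\rho$ is the kernel of the Hurewicz map.

Since $X$ is a smooth projective toric variety, the spectrum $X^{E-TX}$ has one cell of dimension $0$ and cells in even dimensions only. The kernel of the Hurewicz map is therefore generated by the class $\eta^2$ on the bottom cell. This class vanishes if and only if some $2$-cell is attached by $\eta$. That happens if and only if $\mathrm{Sq}^2$ of the Thom class is non-zero, that is, $w_2(E-TX)\neq0$. Finally,
\[
c_1(TX)-c_1(E)=\sum_\alpha\kappa_\alpha D_\alpha .
\]
This class is even if and only if $\kappa_\alpha\equiv\langle u,v_\alpha\rangle \bmod 2$ for some $u\in\Z^n$ and all $\alpha$. \hfill$\qed$

\subsection{Proofs of Corollary \ref{cor:toric} and Remark \ref{rem:Pn}}
By the Riemann existence theorem, the Galois group of the maximal extension unramified over $\cU$ is the profinite completion of $G$. The $l$-th roots of the coordinates, the Jacobians and the resultants generate the extension that corresponds to the image of $G$ in
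\[
\big((\Z/l)^{n+1}\wreath\sym_N\big)\times(\Z/l)^m .
\]
The kernels of these reductions are cofinal among the subgroups of finite index in $\mathcal G$. The group $G$ is a central extension of the finitely generated virtually abelian group $\mathcal G$ by a finite group. It is thus virtually abelian and residually finite. So the kernel of $G\to\mathcal G$ is also the kernel of the map of profinite completions. This proves part 1.

For part 2, the map $S^{2n-1}\to\Omega^\infty\Sigma^\infty S^{2n-1}$ is a rational equivalence. As in Lemma \ref{lem:fib}, we obtain $\pi_i(\Phi)\otimes\Q=H_{i+1}(X;\Q)$ for $1\leq i\leq2n-3$. This vanishes for even $i$. For $2\leq i\leq2n-2$, we have $\pi_i(\cC_N)=\pi_i(\GL_n(\C))^N$, which has rank $N$ for odd $i$ and rank $0$ for even $i$. The result follows from the exact sequence of \eqref{eq:fib} and Theorem \ref{thm:main}.

In Remark \ref{rem:Pn}, the group $G$ has torsion because $\mathcal G$ contains the alternating group. For forms on $\PP^n$, the exact sequence of the bundle $\Fr\to\PP^n$ gives $\Gamma=\Z/e$ and $\pi_2(\Fr)=0$. The $2$-cell of the Thom spectrum is attached by $e\eta$, so $\pi_2(X^{E-TX})$ is $\Z$ for odd $e$ and $\Z\oplus\Z/2$ for even $e$. The half-twists generate $G$ and map to the element $(1,1)$ of the abelianisation $\Z/e\times\Z/2$ of the wreath product. This element generates a subgroup of index $\gcd(e,2)$, and we conclude by Theorem \ref{thm:pi1}. \hfill$\qed$

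\end{document}
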